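# Large finite clusters in slightly supercritical high-dimensional percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the volume and radius tails of finite clusters in high-dimensional percolation at $p=p_c+\varepsilon$, uniformly in small $\varepsilon$ and in the size of the cluster. The volume tail is exponential, with rate of order $\varepsilon^2$, up to volume $\varepsilon^{1-d/2}$. Beyond that it is of surface order, with cost $\varepsilon^{5/2}$ per unit area. In particular, the supercritical exponents take their mean-field values $\gamma'=1$, $\Delta'=2$ and $\nu'=1/2$.

## 1. Results

Consider bond percolation on $\mathbb Z^d$ with edges $\{x,y\}$, $0<\|x-y\|_1\le\kappa$. Assume that $\kappa=1$ and $d\ge11$, or that $d\ge7$ and $\kappa$ is sufficiently large. Let $\mathcal C$ be the cluster of the origin and $\operatorname{rad}\mathcal C=\sup_{x\in\mathcal C}\|x\|_\infty$. Throughout, $p=p_c+\varepsilon$ with $0<\varepsilon\le\varepsilon_0$. The positive constants $\varepsilon_0,c,C$ depend only on $d$ and $\kappa$. Put
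$$\Phi(n)=\min\big\{\varepsilon^2n,\ \varepsilon^{5/2}(n/\varepsilon)^{(d-1)/d}\big\}.$$

**Theorem 1.** For every $n\ge1$,
$$c\,n^{-1/2}e^{-C\Phi(n)}\le \mathbb P_p(n\le|\mathcal C|<\infty)\le C\,n^{-1/2}e^{-c\Phi(n)}.$$

**Theorem 2.** For every $r\ge1$,
$$c\,r^{-2}e^{-C\sqrt\varepsilon\, r}\le \mathbb P_p(r\le\operatorname{rad}\mathcal C<\infty)\le C\,r^{-2}e^{-c\sqrt\varepsilon\, r}.$$

**Corollary 3.** For each integer $k\ge1$, $\mathbb E_p[|\mathcal C|^k;|\mathcal C|<\infty]\asymp_k\varepsilon^{1-2k}$. The supercritical correlation length, defined as the inverse exponential decay rate of the probability in Theorem 2, is of order $\varepsilon^{-1/2}$. Thus $\gamma'=1$, $\Delta'=2$ and $\nu'=1/2$, in the sense of bounded ratios.

The proofs use only $d>6$ and the inputs (I1)–(I4) below. For the nearest-neighbour lattice with $7\le d\le10$, the results are conditional on those inputs.

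### Previous results

For fixed $p>p_c$, the volume tail is $\exp(-\Theta(n^{(d-1)/d}))$ and the radius tail is exponential [ADS, CCN, GM, KZ]. These results do not give the dependence on $\varepsilon$. In general dimension, the correlation length is at most $\exp(C\varepsilon^{-2})$ [DKT].

In high dimensions, sharp tails were known at and below $p_c$ [BA, KN, HMS, CHS], as was the volume upper bound inside the window $n\le\varepsilon^{-2}$ [H1]. Hutchcroft [H1] obtained the supercritical tails on nonamenable graphs satisfying an $L^2$ condition, and noted that the problem on $\mathbb Z^d$ was open even for very large $d$.

Two recent papers come closest.

- Gu, Hutchcroft and Li [GHL] determine the near-critical diffusivity, time constant and slab thresholds, assuming two-point asymptotics and $d\ge9$. They state that the sharp theory of large finite clusters remains open.
- Bai, Gu and Peres [BGP] prove that the minimal spanning forest is disconnected in high dimensions. Along the way they use capacity to bound the volume moments and the radius tail of the region invaded before a slightly supercritical cluster is reached. Their capacity estimates are closely related to Lemmas 6 and 8 below.

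The new results here are the matching two-sided bounds of Theorems 1 and 2, for all $n$ and $r$, and their consequence, Corollary 3. The bounds include the polynomial prefactors and the crossover to surface order.

### Method and credit

The starting point is the mechanism behind the high-disorder theorem of Makowiec, Salvi and Sun [MSS, Section 4], which builds on [ABR]. They couple percolation at nearby supercritical levels. They then show that each new cluster met by an exploration is the giant with probability of order $\varepsilon$, so that avoiding the giant for long is exponentially unlikely.

On the complete graph, this probability comes from exchangeability. We prove a lattice version: a boundary edge of a cluster of volume at most $\varepsilon^{1-d/2}$ leads to infinity, on average, with probability of order $\varepsilon$. The gap between two levels then turns these contacts into an exponential cost.

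Several other ideas are borrowed. Lemma 4 is a change of measure in the spirit of [DM]. Lemma 5 uses tree splitting with the BK inequality, as in [H3]. The multiscale decomposition in Lemma 6 is modelled on [AS]. Lemma 7 sharpens a sprinkling argument from [H2, DERST]. Section 6 is a dynamic renormalisation in the style of [GM]; renormalisation at the correlation length without local uniqueness appears in [GHL].

## 2. Preliminaries

Write $|x|$ for the sup norm, $\Lambda_r=\{x:|x|\le r\}$, and $\Delta$ for the degree. The cluster of $x$ is $\mathcal C_x$, and its radius is measured from $x$. For $e$ in the edge boundary $\partial S$, its endpoints are $e^-\in S$ and $e^+\notin S$. "Off $S$" means using no vertex of $S$. We write $(\omega_s)$ for the monotone coupling by uniform edge labels.

Let $\tau_D(x,y)$ be the **critical** probability that $x$ and $y$ are connected using only vertices of $D$. It is zero unless $x,y\in D$. Let $\tau=\tau_{\mathbb Z^d}$, and put
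$$G(x)=(1+|x|)^{2-d},\qquad U(A)=\sup_z\sum_{a\in A}G(a-z),$$
$$L=\varepsilon^{-1/2},\qquad V=\lfloor L^{d-2}\rfloor,\qquad \rho=\frac{d-6}{d-2}.$$
For $n\le V$ we have $\Phi(n)=\varepsilon^2n$. For $n>V$,
$$\Phi(n)\asymp\varepsilon^2V^{1/d}n^{1-1/d}\asymp V^\rho(n/V)^{1-1/d}\ge n^\rho.\tag{1}$$

Besides the BK inequality and Russo's formula, we use the following published results.

**(I1)** $\tau(x,y)\le CG(x-y)$ for all $x,y$ [Ha, HHS, FH]. Also $\tau_{\Lambda_{2r}}(x,y)\ge cG(x-y)$ for $x,y\in\Lambda_r$ [CH].

**(I2)** $\mathbb P_{p_c}(|\mathcal C|\ge n)\ge cn^{-1/2}$. For $\delta\ge0$, $\mathbb P_{p_c+\delta}(|\mathcal C|\ge n)\le C(n^{-1/2}+\delta)$ and $\theta(p_c+\delta):=\mathbb P_{p_c+\delta}(|\mathcal C|=\infty)\asymp\delta$. See [AB, BA] and [H1, Lemma 2.1].

**(I3)** For $0\le\delta\le p_c/2$,
$$cr^{-2}e^{-C\sqrt\delta r}\le\mathbb P_{p_c-\delta}(\operatorname{rad}\mathcal C\ge r)\le Cr^{-2}e^{-c\sqrt\delta r},$$
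$$\mathbb P_{p_c-\delta}(|\mathcal C|\ge n)\le Cn^{-1/2}e^{-c\delta^2n}.$$
See [KN], [HMS, Theorem 1.2] and [H1, Section 4].

**(I4)** For every finite $W$ and $a\in W$, $\sum_{e\in\partial W}\tau_W(a,e^-)\ge1$ [DT].

To *explore* a cluster is to query, one at a time and by a fixed rule, the edges from discovered to undiscovered vertices.

**Lemma 4.** (a) Let $\mu,\nu$ be product measures whose edge parameters lie in a fixed compact subinterval of $(0,1)$ and differ by at most $\delta$. Suppose $E$ is decided by a finite decision tree that always queries at most $N$ edges on which the parameters differ. Then
$$\sqrt{-\log\mu(E)}\le\sqrt{-\log\nu(E)}+C\delta\sqrt N.$$

(b) Suppose $E$ is decided by exploring $\mathcal C$ until it is exhausted or $n$ vertices have been found. For $s,s'\in[p_c-\varepsilon,p_c+\varepsilon]$,
$$\mathbb P_s(E)\le\mathbb P_{s'}(E)+Ce^{C\varepsilon^2n}\big(n^{-1/2}\,\mathbb P_{s'}(E)\big)^{1/2}.$$

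*Proof.* (a) Let $Z$ be the likelihood ratio $d\nu/d\mu$ of the transcript. Under $\nu$, each nonzero increment of $\log Z$ has range $O(\delta)$ and conditional mean $O(\delta^2)$. Hoeffding's lemma gives $\mathbb E_\mu Z^{1+t}=\mathbb E_\nu Z^t\le e^{Ct(1+t)\delta^2N}$ for $t>0$. By Hölder's inequality,
$$-\log\mu(E)\le(1+1/t)(-\log\nu(E))+C(1+t)\delta^2N.$$
Now optimise in $t$.

(b) Let $T\le\Delta\min(n,|\mathcal C|)$ be the number of queries, and $Z=d\mathbb P_s/d\mathbb P_{s'}$ on transcripts. Put
$$\chi=\frac{(s-s')^2}{s'(1-s')},\qquad s''=\frac{s^2}{s'(1+\chi)}=p_c+O(\varepsilon).$$
Summing over transcripts gives $\mathbb E_{s'}Z^2=\mathbb E_{s''}(1+\chi)^T$. By (I2),
$$\operatorname{Var}_{s'}Z\le\chi e^{\chi\Delta n}\,\mathbb E_{s''}T\le C\varepsilon^2e^{C\varepsilon^2n}(\sqrt n+\varepsilon n)\le Cn^{-1/2}e^{C'\varepsilon^2n}.$$
Apply Cauchy–Schwarz to $\mathbb E_{s'}[(Z-1)\mathbf 1_E]$. ∎

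We record two consequences. Call $x$ *$u$-large* if $|\mathcal C_x|\ge u^4$ or $\operatorname{rad}\mathcal C_x\ge u$. This increasing event depends only on edges inside $x+\Lambda_{u+\kappa}$. Part (b), with $s'=p_c$ and $n=\lceil u^4\rceil$, gives
$$\mathbb P_p(x\text{ is }u\text{-large})\le Cu^{-2}\qquad(1\le u\le L).\tag{2}$$

Next, for a large constant $b$, (I2) gives $\mathbb P_{p_c}(n\le|\mathcal C|<bn)\ge cn^{-1/2}$. Part (b), with $s=p_c$ and $s'=p$, then gives
$$\mathbb P_p(n\le|\mathcal C|<\infty)\ge cn^{-1/2}e^{-C\varepsilon^2n}\qquad(n\ge1).\tag{3}$$

## 3. Large clusters are not concentrated

**Lemma 5.** There is $C_0\ge1$ such that, for finite $X$, $1\le u\le L$ and $t\ge C_0|X|u^{-2}$,
$$\mathbb P_p(X\text{ contains at least }t\ u\text{-large vertices})\le e^{-ct/u^4}.$$

*Proof.* Restrict the configuration to a finite box containing $X+\Lambda_{u+\kappa}$, and let $s=\lceil u^4\rceil$.

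Each cluster with at least $s$ vertices can be partitioned into open connected pieces with sizes in $[s,(\Delta+1)s]$. To do so, root a spanning tree and repeatedly remove a minimal descendant subtree with at least $s$ vertices. Attach the final remainder to the last piece removed. Regard each smaller cluster as a single piece. If $x\in X$ is $u$-large, the open edges of its piece witness this.

Let $k=\lceil t/(2(\Delta+1)s)\rceil$. On the event in question, at least $(t/2)^k$ ordered $k$-tuples of $u$-large vertices of $X$ lie in distinct pieces. By BK and (2), the expected number of such tuples is at most $(C|X|u^{-2})^k$. For $C_0$ large, Markov's inequality gives the bound $e^{-k}$. ∎

Call $A$ *sparse* if
$$\sum_{a\in A:\,|a-z|\le L}G(a-z)\le M\qquad\text{for every }z,$$
where the constant $M\ge1$ is fixed in the next proof. Subsets of sparse sets are sparse. A sparse set has at most $CV$ points in any cube of side $L$. Moreover,
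$$A\text{ sparse and }|A|\le V\quad\Longrightarrow\quad U(A)\le M+1.\tag{4}$$

Call $H$ *$n$-admissible* if $|H|=n$, $H\subset\Lambda_{\kappa n}$, and $H$ induces at most $n^{1-1/d}$ components in the lattice.

**Lemma 6.** Let $\ell=\min(L,n^{1/(d-2)})$. The probability under $\mathbb P_p$ that some $n$-admissible set of $\ell$-large vertices has no sparse subset of size at least $n/2$ is at most
$$Ce^{-n/\ell^4}=C\exp(-\max\{\varepsilon^2n,n^\rho\}).$$

The exceptional event is increasing, so the bound also holds for smaller edge parameters. Since $n\ge\ell^4$, the lemma applies to every open connected set of $n$ vertices containing $0$.

*Proof.* For each $r\in\{1,2,4,\dots\}$ with $r\le\ell$, tile $\mathbb Z^d$ by cubes of side $r$. Put
$$\alpha_r=r^{-1/6}+(r/\ell)^{1/6},\qquad\text{so that }\sum_r\alpha_r\le20.$$
Let $b\ge1$ be a large constant. Given an admissible $H$, call an $r$-cube *heavy* if it contains more than $C_0b\alpha_rr^{d-2}$ points of $H$.

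Delete the points in all heavy cubes, and call the remainder $A$. Summing over dyadic shells, the points of $A$ within distance $\ell$ of $z$ contribute at most $Cb$ to $\sum_aG(a-z)$. If $\ell<L$, all other points contribute at most $n\ell^{2-d}=1$. Thus $A$ is sparse with $M=Cb+1$.

If $|A|<n/2$, then for some $r$ the union $X$ of the heavy $r$-cubes contains at least $\alpha_rn/40$ points of $H$. Put $u=r(b\alpha_r)^{-1/2}$. Then $u\le\ell$, and $u\ge1$ because a heavy cube exists. The set $X$ contains at least
$$\max\{\alpha_rn/40,\ C_0|X|u^{-2}\}$$
$u$-large vertices. For fixed $X$, Lemma 5 bounds the probability of this by
$$\exp(-cb^2\alpha_r^3nr^{-4}).\tag{5}$$

We now count the possible sets $X$. Since $d\ge7$, the number of heavy cubes is at most $k=\lceil nr^{-19/4}\rceil$. Also $k\le\min(n,2nr^{-19/4})$. So $X$ is specified by $k$ points of $H$, with repetitions allowed. We claim that there are at most $\exp(Ck\log 2r)$ possibilities.

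If $r\ge n^{1/(5d)}$, the trivial bound $(Cn)^{dk}$ suffices. Otherwise, traverse each component of $H$ by a depth-first walk. List the starting points of these walks and the $k$ chosen points in order of appearance. Since $k\ge n^{1-19/(20d)}$, the starting points and their places in the list can be chosen in at most $e^{Ck}$ ways. Encode each chosen point by its displacement from the preceding entry. These $k$ vectors have total $\ell^1$ norm at most $2\kappa n$, giving at most $(Cn/k)^{dk}$ choices. This proves the claim.

Finally, $k\log2r\le Cnr^{-9/2}\le C\alpha_r^3nr^{-4}$. For $b$ large, (5) and a union bound show that scale $r$ contributes at most
$$\exp(-\alpha_r^3nr^{-4})\le\exp\big(-(n/\ell^4)(\ell/r)^{7/2}\big).$$
Sum over $r$, using $n\ge\ell^4$. ∎

## 4. Contacts with the infinite cluster

Let $q=p_c+\varepsilon/2$. For finite $S$, define
$$\psi(S)=\sum_{e\in\partial S}\mathbb P_q(e^+\leftrightarrow\infty\text{ off }S).$$

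**Lemma 7.** For $t>0$,
$$\mathbb P_p(|\mathcal C|<\infty,\ \psi(\mathcal C)\ge t)\le\frac{\theta(p)}{e^{\varepsilon t/2}-1}.$$

*Proof.* Write $\omega_p=\omega_q\cup\zeta$, where $\zeta$ is independent percolation of density $\eta\ge\varepsilon/2$. Let $K$ be the union of the infinite clusters of $\omega_q$. If $0\notin K$, let $H$ be the $\omega_p$-cluster of $0$ off $K$, and let $Z$ count the edges between $H$ and $K$.

The cluster $\mathcal C$ is finite exactly when $0\notin K$, $H$ is finite, and none of these $Z$ edges is in $\zeta$. Given $K$ and $H$, the last condition has probability $(1-\eta)^Z$. Hence
$$\mathbb E[(1-\eta)^{-Z}-1;\,|\mathcal C|<\infty]=\mathbb E[1-(1-\eta)^Z;\,0\notin K,\ |H|<\infty]\le\theta(p).$$

For finite $S$, the event $\{\mathcal C=S\}$ is independent of the edges off $S$. On this event, $K$ is the union of the infinite $\omega_q$-clusters off $S$. Thus $\mathbb E[Z\mid\mathcal C=S]=\psi(S)$. Conditional Jensen gives $\mathbb E[e^{\varepsilon\psi(\mathcal C)/2}-1;\,|\mathcal C|<\infty]\le\theta(p)$, and the claim follows. ∎

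**Lemma 8.** If $S$ is finite and $\emptyset\ne A\subset S$, then $\psi(S)\ge c\varepsilon|A|/U(A)$.

*Proof.* Fix a box $\Lambda\supset S$ and $s\in[p_c,q]$. Let $K$ consist of $\Lambda^c$ and all vertices connected to it off $S$. Let $D=(S\cup K)^c$, let $J$ count the edges between $S$ and $K$, and put
$$\Sigma=\sum_{e\in\partial S}\sum_{f\in\partial K}\tau_D(e^+,f^+),\qquad F(s)=\mathbb E_sJ.$$

If $e^+$ and $f^+$ are connected in $D$, then $f$ is closed and pivotal for $\{e^+\in K\}$. Given $K$, the edges inside $D$ are independent with parameter $s\ge p_c$. Russo's formula therefore gives $F'(s)\ge\mathbb E_s\Sigma$.

Apply (I4) to $W=K^c$ and $a\in A$. Split each path ending outside $S$ at its last exit from $S$, and use BK:
$$1\le\sum_{f\in\partial K:\,f^+\in S}\tau(a,f^+)+\sum_{e\in\partial S}\sum_{f\in\partial K}\tau(a,e^-)\tau_D(e^+,f^+).$$
Summing over $a$ gives $|A|\le CU(A)(J+\Sigma)$. Thus $F+F'\ge c|A|/U(A)$ on $[p_c,q]$. Integrating $(e^sF)'$ gives $F(q)\ge c\varepsilon|A|/U(A)$. Let $\Lambda\uparrow\mathbb Z^d$. ∎

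**Proof of Theorem 1 for $n\le V$.** The lower bound is (3). For $n\le L^4$, the upper bound is (I2).

Let $L^4\le n\le V$. Outside the exceptional event of Lemma 6, if $n\le|\mathcal C|<\infty$ then $\mathcal C$ contains a sparse set of size between $n/2$ and $n$. By (4) and Lemma 8, $\psi(\mathcal C)\ge c\varepsilon n$. Lemma 7 gives
$$\mathbb P_p(n\le|\mathcal C|<\infty)\le Ce^{-\max\{\varepsilon^2n,\,n^\rho\}}+C\varepsilon e^{-c\varepsilon^2n}\le Cn^{-1/2}e^{-c'\varepsilon^2n}.\qquad∎$$

## 5. Proof of Theorem 2

Write $\lambda=r/L$.

**Lower bound.** Let $E=\{\operatorname{rad}\mathcal C\ge r,\ |\mathcal C|<n\}$, and let $b$ be a large constant. If $r\le L$, take $n=\lceil br^4\rceil$ and $s=p_c$. If $r>L$, take $n=\lceil b\lambda L^4\rceil$ and $s=p_c-\varepsilon$. In both cases (I3) gives $\mathbb P_s(E)\ge cr^{-2}e^{-C\lambda}$. By Lemma 4(b),
$$\mathbb P_p(E)\ge c\min\big\{\mathbb P_s(E),\ \sqrt n\,e^{-C\varepsilon^2n}\,\mathbb P_s(E)^2\big\}\ge cr^{-2}e^{-C'\lambda}.$$

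**Upper bound for $r\le L^2/2$.** For $r\le L$, use (2). For $r\ge L$, put $v(r)=\lceil\eta L^3r\rceil$, where $\eta>0$ is a small constant. Call an exploration *$r$-thin* if one of its first $v(r)$ vertices is at distance at least $r$ from its start.

By (I3) and Lemma 4(b) with $s'=p_c-\varepsilon$, for $\eta$ small enough,
$$\mathbb P_p(r\text{-thin})\le CL^{-2}e^{-c\lambda}.$$
If $\operatorname{rad}\mathcal C\ge r$ and the exploration is not $r$-thin, then $|\mathcal C|\ge v(r)$. Since $v(r)\le V$ in the present range, Section 4 gives
$$\mathbb P_p(r\le\operatorname{rad}\mathcal C<\infty)\le CL^{-2}e^{-c\lambda}\le Cr^{-2}e^{-c'\lambda}.$$

We also choose $\eta$ small enough that (I3) and Lemma 4(a) give
$$\mathbb P_p(r\text{-thin})\le e^{-cr/L}\qquad(r\ge L)\tag{6}$$
for exploration in any deterministic subgraph of the lattice.

**Upper bound for $r>L^2/2$.** Let $r_0=\lceil L^{3/2}\rceil$, $v=v(r_0)\le V$, and $R_j=10jr_0$. Let $H_j$ be the cluster of $0$ inside $\Lambda_{R_j}$, and let $X_j=H_j\setminus\Lambda_{R_j-\kappa}$. Let $\mathcal F_j$ record $H_j$ and the states of the edges inside $\Lambda_{R_j}$ that meet it.

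Call $j$ *deficient* if $X_{j+1}\ne\emptyset$ but $H_{j+1}$ contains no sparse set $A_j\subset X_j+\Lambda_{r_0}$ with $v/2\le|A_j|\le v$. This event is in $\mathcal F_{j+1}$. We claim that
$$\mathbb P_p(j\text{ is deficient}\mid\mathcal F_j)\le e^{-cr_0/L}.\tag{7}$$

If $|X_j|\ge v|\Lambda_{2L}|$, choose $v$ points of $X_j$ at mutual distances greater than $2L$. They form a sparse set, so $j$ is not deficient.

Otherwise $|X_j|\le L^C$. If $X_{j+1}\neq\emptyset$, consider the last vertex $x\in H_j$ on an open path from $0$ to $X_{j+1}$. Then $x\in X_j$, and $x$ is connected to distance $r_0$ by unrevealed edges. The exploration from $x$ in the unrevealed subgraph is therefore either $r_0$-thin, or finds an open connected set of $v$ vertices in $x+\Lambda_{r_0}$. In the second case that set lies in $H_{j+1}$. By (6), Lemma 6 and a union bound over $x$, the conditional probability of deficiency is at most $L^C(e^{-cr_0/L}+Ce^{-\varepsilon^2v})$. This proves (7), since $r_0/L\ge\sqrt L$.

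Let $k=\lfloor r/(10r_0)\rfloor-1$. By (7), at least half of $1,\dots,k$ are deficient with probability at most $2^ke^{-ckr_0/(2L)}\le e^{-c'r/L}$.

Otherwise, on $\{\operatorname{rad}\mathcal C\ge r\}$, at least $k/2$ of the sets $A_j$ exist. Their union $A$ has $|A|\ge cL^3r$. The sets lie in separated concentric shells, so (4) gives
$$U(A)\le C+Cv\sum_{i\ge1}(ir_0)^{2-d}\le C.$$
Lemmas 8 and 7 bound the probability that $\mathcal C$ is finite and contains such a set by $Ce^{-cr/L}$. The prefactor $r^{-2}$ can be inserted by decreasing $c$, since $r/L\ge\sqrt{r/2}$. ∎

## 6. The surface-order upper bound

**Proposition 9.** If a finite set $S$ contains a sparse set $A_*$ with $|A_*|\ge V/2$, then
$$\psi(S)\ge c\varepsilon V^{1/d}|A_*|^{1-1/d}.$$

Given this, Lemmas 6 and 7 bound $\mathbb P_p(n\le|\mathcal C|<\infty)$ by $Ce^{-\varepsilon^2n}+Ce^{-c\Phi(n)}$ for $n>V$. By (1), this proves the upper bound of Theorem 1.

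To prove the proposition, we grow the infinite cluster towards $S$, block by block. Each step either is likely to advance or makes many contacts with $S$ in expectation.

### 6.1 A growth process

Let $S$ be any vertex set, let $K\subset S^c$, and let $D=(S\cup K)^c$. Suppose the edges inside $D$ carry unexplored critical percolation.

To *grow $K$ in a finite region $Q$*, give each edge inside $Q$ a rate-one Poisson clock. When an edge from $K$ to $D$ rings, add to $K$ the whole critical cluster in $D$ of its outer endpoint. Given the history, the configuration inside the new $D$ is again critical percolation.

Let $J$ count the edges inside $Q$ between $K$ and $S$. For a target set $Y\subset Q$, let $N=|K\cap Y|$. The drifts of these increasing processes are
$$\dot N=\sum_e\sum_{y\in Y}\tau_D(e^+,y),\qquad \dot J=\sum_e\sum_f\tau_D(e^+,f^+),$$
where $e\in\partial K$ and $f\in\partial S$ range over edges inside $Q$. For every $A\subset K$,
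$$\sum_{a\in A}\sum_{y\in Y\setminus K}\tau_Q(a,y)\le CU(A)\big[\dot N+U(Y)(J+\dot J)\big].\tag{8}$$

To see this, split a simple path from $a$ to $y$ at its last exit from $K$, and then at its first subsequent entrance to $S$, if there is one. BK gives
$$\tau_Q(a,y)\le\sum_e\tau(a,e^-)\Big[\tau_D(e^+,y)+\mathbf 1_{e^+\in S}\,\tau(e^+,y)+\sum_f\tau_D(e^+,f^+)\tau(f^-,y)\Big].$$
Sum over $a$ and $y$, using (I1).

### 6.2 The block exploration

Let $m$ be a large constant. We always take $\varepsilon$ small after choosing $m$. In this section, constants are independent of $m$ unless they carry it as a subscript.

Choose an odd integer $h\in[mL,2mL]$. For $i\in\mathbb Z^d$, put
$$B_i=hi+\Lambda_{(h-1)/2},\qquad Q_i=hi+\Lambda_{4h}.$$
The blocks $B_i$ tile the lattice, and each vertex lies in at most $9^d$ regions $Q_i$. Let $q_1=p_c+\varepsilon/4$ and $t_0=9^{-d}\varepsilon/4$.

Start from a random set $K_0\subset S^c$ with two properties:

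1. Given the initial information, which includes $K_0$, the configuration $\omega_{p_c}$ inside $(S\cup K_0)^c$ is critical percolation.
2. Every vertex of $K_0$ lies in an $\omega_{q_1}$-connected subset of $K_0$ with at least $V$ vertices.

Call $i$ *occupied* once $|K\cap B_i|\ge V$. Repeatedly take the first occupied, unprocessed block $i$ in a fixed enumeration. *Process* it by growing $K$ in $Q_i$ for time $t_0$, with new clocks. Every occupied block is eventually processed.

Sample the clocks for all blocks in advance. Let $\omega^*$ consist of $\omega_{q_1}$ and all edges that ring in any of them. This is a product configuration with parameters at most $q$. Property 2 holds for $K$ at all times, with $\omega^*$ in place of $\omega_{q_1}$.

**Bad blocks.** Call $i$ *bad* if the exceptional event of Lemma 6, with $n=V$ and centred at $hi$, occurs in $\omega^*$ for a subset of $hi+\Lambda_h$. This depends only on edges inside $Q_i$. Considering residue classes modulo $9$, any $j$ specified blocks are all bad with probability at most
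$$(Ce^{-V^\rho})^{j/9^d}.\tag{9}$$

Call a processed block $i$ *fertile* if, at the start of its step, $K\cap(hi+\Lambda_h)$ contains a set $A$ with $|A|\ge V/2$ and $U(A)\le M+1$.

A processed block that is not bad is fertile. Indeed, by property 2, every lattice component of $K\cap(hi+\Lambda_h)$ that meets $B_i$ has at least $cL$ vertices. Take such components one at a time, trimming the last, to obtain exactly $V$ vertices in at most $CV/L+1\le V^{1-1/d}$ components. These vertices are $V^{1/(d-2)}$-large, again by property 2. Since the block is not bad, this set has a sparse subset of size at least $V/2$, and (4) applies.

**One step.** For a processed block $i$, let $g_i$ be the expected value of $J$ at the end of its step, given the past. With the same conditioning,
$$\mathbb E\int_0^{t_0}(J+\dot J)\,dt\le2g_i.$$
Suppose $i$ is fertile. By (I1), $\tau_{Q_i}(a,y)\ge ch^{2-d}$ for $a,y\in hi+\Lambda_{2h}$. We apply (8) twice.

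First, let $Y\subset S\cap B_i$ be sparse, with $|Y|\le V$. Then $\dot N=0$, and integrating (8) gives
$$g_i\ge c_m\varepsilon|Y|.\tag{10}$$

Second, let $Y$ be a neighbouring block, and let $\sigma$ be the time at which it becomes occupied. We have $U(Y)\le Ch^2$. Before time $\sigma$ we also have $|Y\setminus K|\ge h^d/2$. Integrating (8) up to $\sigma\wedge t_0$ gives
$$cVh^2t_0\,\mathbb P(\sigma>t_0)\le\mathbb E[N_{\sigma\wedge t_0}-N_0]+Ch^2g_i.$$

The increment of $N$ is at most $V+W$, where $W$ is the largest intersection of $Y$ with an unexplored critical cluster. By BK,
$$\mathbb EW^3\le\sum_{x,y,z\in Y}\mathbb P_{p_c}(x\leftrightarrow y\leftrightarrow z)\le\sum_w\Big(\sum_{x\in Y}\tau(w,x)\Big)^3\le Ch^{d+6}.$$
Since $(d+6)/3<d-2$, we have $\mathbb EW\le V$ for small $\varepsilon$. Therefore
$$\mathbb P(\sigma>t_0\mid\text{past})\le Cm^{-2}+\frac{Cg_i}{\varepsilon V}.\tag{11}$$

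Call a fertile block *charged* if $g_i\ge\varepsilon V/m^2$. Say that a fertile, uncharged block *fails* if some neighbour is unoccupied at the end of its step. By (11) and successive conditioning, any $j$ specified blocks all fail with probability at most $(C/m^2)^j$.

**Safe blocks.** A set of blocks is *$*$-connected* if it is connected under sup-norm adjacency of indices. Call $i$ *safe* if, in every finite $*$-connected set $\Gamma$ with $\operatorname{dist}(i,\Gamma)\le|\Gamma|$, fewer than half the blocks are bad or fail.

There are at most $C^k$ such sets of size $k$. In a violating set, at least a quarter of the blocks are bad or at least a quarter fail. The preceding bounds show that $\sup_i\mathbb P(i\text{ is unsafe})$ is as small as we wish when $m$ is large and then $\varepsilon$ is small.

We use a standard geometric fact [T]. In the nearest-neighbour lattice, or in a cube of it, let $\mathcal D$ be connected and $o\notin\mathcal D$. The outer neighbours of $\mathcal D$ that can be reached from $o$ without entering $\mathcal D$ form a $*$-connected set $\Gamma(\mathcal D,o)$. This set meets every path from $\mathcal D$ to $o$.

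If $\mathcal D$ is a component of the never-occupied blocks, then every block of $\Gamma(\mathcal D,o)$ is bad, is charged, or fails.

### 6.3 Proof of Proposition 9

Let $K_0$ be the set of vertices connected to infinity off $S$ in $\omega_{q_1}$. Property 2 is clear.

For property 1, let $F$ be a finite set of edges off $S$. No endpoint of $F$ belongs to $K_0$ if and only if the same is true after deleting $F$. On this event, deleting $F$ does not change $K_0$. Hence the labels on $F$ are conditionally independent and uniform, as required.

At all times, $K$ is connected to infinity off $S$ in $\omega^*$. Thus
$$\mathbb E\sum_{i\text{ processed}}g_i\le9^d\psi(S).\tag{12}$$

Let $X$ count the vertices of a block that lie in infinite $\omega_{q_1}$-clusters. By (I2), $\mathbb EX\ge c\varepsilon h^d\ge2V$ for large $m$. Lemma 5 with $u=L$ gives $\mathbb EX^2\le C(\varepsilon h^d)^2$. By Paley–Zygmund, $\mathbb P(X\ge V)\ge c_1$, with $c_1$ independent of $m$.

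The set $K_0$ differs from the union of the infinite clusters by an almost surely finite set. So any sufficiently distant block $o$ is initially occupied with probability at least $c_1/2$. Choose $m$ so that each block is unsafe with probability at most $c_1/10$.

Choose $Y_i\subset A_*\cap B_i$ with $|Y_i|=\min(V,|A_*\cap B_i|)$. Put $w_i=|Y_i|/V\le1$ and $w=\sum_iw_i$. Sparseness gives $w\ge c_m|A_*|/V$. By Markov's inequality, with probability at least $c_1/5$, the block $o$ is occupied and safe, and the safe blocks have total weight at least $w/2$. Work on this event.

Let $\Pi$ be the set of charged blocks. It is contained in the deterministic finite set $\{i:Q_i\cap S\ne\emptyset\}$. Let $\mathcal D$ be a component of the never-occupied blocks that contains a safe block, and let $\Gamma=\Gamma(\mathcal D,o)$.

The set $\Gamma$ is finite, since otherwise a large finite connected part of it would contradict the safety of $o$. It therefore separates $o$ or $\mathcal D$ from infinity, where we count $o\in\Gamma$ in the first case.

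In the first case, $\operatorname{dist}(o,\Gamma)\le|\Gamma|$, so more than half of $\Gamma$ is charged. This puts $o$ within distance $4|\Pi|$ of $\Pi$, which is impossible if $o$ was chosen far enough away.

So $\Gamma$ separates $\mathcal D$ from infinity. Because $\mathcal D$ contains a safe block, more than half of $\Gamma$ is charged. Every axis-parallel line through $\mathcal D$ meets $\Gamma$, so the Loomis–Whitney inequality gives $|\Gamma|\ge|\mathcal D|^{1-1/d}$.

Each block borders at most $2d$ components. Hence at most $(4d|\Pi|)^{d/(d-1)}$ safe blocks are never occupied. It follows that either $|\Pi|\ge cw^{1-1/d}$, or the occupied safe blocks have total weight at least $w/4$. Occupied safe blocks are fertile. By the definition of charged and by (10), in either case
$$\sum_ig_i\ge c_m\varepsilon V\min(w,w^{1-1/d})\ge c_m'\varepsilon V(|A_*|/V)^{1-1/d}.$$
Together with (12), this proves the proposition. ∎

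## 7. The surface-order lower bound

Let $E(v,R)$ be the event that the cluster of $0$ inside $\Lambda_R$ has at least $v$ vertices. We first construct one occupied block at small cost.

**Lemma 10.** For every $\delta\in(0,1)$ there is $m_0$ such that, for all small $\varepsilon$,
$$\mathbb P_{p_c}(E(V,m_0L))\ge e^{-\delta V^\rho}.$$

*Proof.* We choose a large constant $b$, and then a large integer $v_0$. Put
$$v_j=2^jv_0,\qquad r_j=\lceil bv_j^{1/(d-2)}\rceil,\qquad R_0=\kappa v_0,\qquad R_{j+1}=R_j+2r_j.$$
We prove by induction, up to the first $j$ with $v_j\ge V$, that
$$\mathbb P_{p_c}(E(v_j,R_j))\ge e^{-\delta v_j^\rho/2}.\tag{13}$$
For $j=0$ this follows from (I2).

Assume (13), with $v_j<V$. Let $Q=\Lambda_{R_{j+1}}$, and let $K$ be the critical cluster of $0$ inside $Q$. By Lemma 6, with probability at least $\frac12e^{-\delta v_j^\rho/2}$, the set $K\cap\Lambda_{R_j}$ contains a sparse set $A$ with $v_j/2\le|A|\le v_j$.

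On this event, grow $K$ in $Q$, with $S=Q^c$ and $Y=Q$. Then $J=\dot J=0$. Let $\sigma$ be the first time at which $|K|\ge2v_j$. Before $\sigma$, at least half of each box $a+\Lambda_{r_j}$, $a\in A$, lies outside $K$. So (I1) and (8) give $\dot N\ge cv_jr_j^2$, and hence
$$cv_jr_j^2\,t\,\mathbb P(\sigma>t)\le2v_j+|Q|\,\mathbb P(\sigma\le t).$$
Taking $t=C_1r_j^{-2}$ with $C_1$ large forces $\mathbb P(\sigma\le t)\ge1/|Q|$. For $v_0$ large, $|Q|\le(Cv_j)^d$. Thus
$$\mathbb P_{p_c+t}(E(v_{j+1},R_{j+1}))\ge(Cv_j)^{-d}e^{-\delta v_j^\rho/2}.$$

This event is decided by at most $2\Delta v_j$ queries. Lemma 4(a) gives
$$\sqrt{-\log\mathbb P_{p_c}(E(v_{j+1},R_{j+1}))}\le\big(\sqrt{\delta/2}+Cb^{-2}\big)v_j^{\rho/2}+C\sqrt{\log v_j}.$$
For $b$ and then $v_0$ large, the right side is at most $\sqrt{\delta/2}\,(2v_j)^{\rho/2}$. This completes the induction. At the last step, $v_j\le2V$ and $R_j\le\kappa v_0+CbL$. ∎

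**Proof of the lower bound in Theorem 1 for $n>V$.** Apply Lemma 10 with $\delta=9^{-d}/2$. Let $F$ be the event that $E(V,m_0L)$ occurs in $\omega_{p_c}$. Fix a large $m\ge3m_0$, and put
$$k=\lceil(n/V)^{1/d}\rceil,\qquad R=(k+4)h.$$

*Filling a box.* Condition on $F$. Run the exploration of Section 6.2 with $S=\Lambda_R^c$, taking $K_0$ to be the critical cluster of $0$ inside $\Lambda_R$. Process only blocks with indices in $\Lambda_k$. Both starting properties hold, block $0$ is occupied, and no block is charged.

The bound on failures is unchanged by the conditioning. Dividing (9) by $\mathbb P(F)$ shows that any $j\ge1$ specified blocks are all bad with conditional probability at most $e^{-cjV^\rho}$. Hence, for $m$ large, with conditional probability at least $1/2$, block $0$ and at least half of the blocks in $\Lambda_k$ are safe.

In that case every safe $i\in\Lambda_k$ becomes occupied. Otherwise, a $*$-connected set $\Gamma$ of bad or failed blocks separates $0$ from $i$ in $\Lambda_k$. Safety places both $0$ and $i$ at distance greater than $|\Gamma|$ from $\Gamma$. The bounding box of $\Gamma$ then contains neither of them and has all sides shorter than $k$. Its complement in $\Lambda_k$ is connected, a contradiction.

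Thus $|K|\ge k^dV\ge n$. Since $\omega^*$ can be completed to $\omega_p$ by independent sprinkling,
$$\mathbb P\big(E(n,R)\text{ occurs in }\omega_p\mid F\big)\ge1/2.\tag{14}$$

*Making the cluster finite.* Using the same labels, define a configuration with parameter $p$ on edges inside $\Lambda_R$ and parameter $p_c-\varepsilon$ on all other edges. Call its law $\nu$. In this configuration, let $X$ count the vertices $z\notin\Lambda_{R-\kappa}$ with
$$\operatorname{rad}\mathcal C_z\ge\max(L,\ |z|-R-\kappa).$$
Then $|\mathcal C\setminus\Lambda_{R-\kappa}|\le X$. Also, $X$ does not depend on the labels inside $B_0$, so it is independent of $F$.

Use (2) when $|z|-R-\kappa\le L$, and (I3) otherwise. This gives
$$\mathbb EX\le CL^{-2}\sum_{j\ge0}(R+j)^{d-1}e^{-cj/L}\le C_2R^{d-1}/L.$$
By (14) and Markov's inequality, the event
$$E'=\big\{|\mathcal C|\ge n,\ |\mathcal C\setminus\Lambda_{R-\kappa}|\le4C_2R^{d-1}/L\big\}$$
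satisfies $\nu(E')\ge\frac14e^{-\delta V^\rho}$.

To decide $E'$, explore $\mathcal C$ and stop as soon as the second condition is violated. This queries at most $CR^{d-1}/L$ edges on which $\nu$ and $\mathbb P_p$ differ. Since $R\le CL(n/V)^{1/d}$, Lemma 4(a) and (1) give
$$-\log\mathbb P_p(E')\le CV^\rho+C\varepsilon^2R^{d-1}/L\le C\Phi(n).$$
On $E'$ we have $n\le|\mathcal C|<\infty$. This completes the proof of Theorem 1. ∎

**Proof of Corollary 3.** The $k$th truncated moment is comparable to $\sum_nn^{k-1}\mathbb P_p(n\le|\mathcal C|<\infty)$. By Theorem 1, the terms with $n\le V$ sum to order $\varepsilon^{1-2k}$. By (1), the remaining terms sum to $O_k(1)$. The statement about the correlation length follows from Theorem 2. ∎
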